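\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ra}{\rightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}

\begin{document}

\title[Limits of complete intersections]{Nondeformability of complete intersections and deformation in the large of cubics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about the limits of complete intersections in smooth families of compact complex manifolds. The limit is not supposed to be K\"ahler; in general a limit of projective manifolds need not be (cf. \cite{hir62}).

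By a {\bf family} we mean a proper holomorphic submersion $\pi : \Xi \ra \Delta$ onto a disk, with connected fibres $X_t$. A manifold $X$ is {\bf globally nondeformable} if, in every family with $X_t \cong X$ for $t \neq 0$, also $X_0 \cong X$. The {\bf deformations in the large} of $X$ are the manifolds which can be joined to $X$ by a finite chain of families.

The problem of determining these limits goes back to Kodaira and Spencer (\cite{k-s58}). Siu (\cite{siu89}) proved that $\PP^n$ is globally nondeformable, and Hwang (\cite{hw95}) proved the same for quadrics of dimension $\geq 3$. For the other irreducible Hermitian symmetric spaces of compact type, the theorem of Hwang and Mok (\cite{h-m98}) has a K\"ahler hypothesis. Recently M.-L. Li (\cite{li26}) settled Siu's nondeformability problem for Moishezon manifolds of Kodaira dimension $\geq 0$. Among complete intersections this leaves the Fano ones, beginning with the cubics. We settle the problem for all complete intersections of dimension $\geq 3$.

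The strategy is to extend the embeddings of the manifolds $X_t$ to a meromorphic map of $X_0$, and to show that this map is unramified. The difficulty is that the map may have base points and may contract $X_0$, while the limit of $\hol(1)$ is not known to be nef.

In section 2 we collect the properties of the central fibre, and prove a lemma on twisted vector fields in the spirit of Mori--Sumihiro and Wahl (\cite{m-s78}, \cite{wa83}). Limits of vector fields were already the tool of Siu and Hwang, but the other complete intersections have no vector fields. In section 3 we replace them by local ones, obtained by inverting the differential of the embedding. In section 4 we show that ramification produces a base point where one of these fields is radial, and we study the family at such a point.

Section 5 contains the first main result.

\medskip
{\bf Theorem 5.4}:
{\it Let $\{Y_t\}_{t \in \Delta}$ be a family of smooth complete intersections of dimension $n \geq 3$ in a projective space, and let $\{X_t\}_{t \in \Delta}$ be any family such that $X_t \cong Y_t$ for $t \neq 0$. Then $X_0 \cong Y_0$.}

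\medskip
{\bf Corollary 5.5}:
{\it Every smooth complete intersection of dimension $\geq 3$ is globally nondeformable.}
\medskip

Uniqueness of the limit is a theorem of Matsusaka and Mumford (\cite{m-m64}) for polarized families with a non ruled special fibre. Cheltsov and Park (\cite{c-p02}) proved it for smooth Fano fibrations whose general fibre is a hypersurface of index one. Benoist (\cite{ben13}) proved it when $X_0$ is already known to be a complete intersection of the same type; we use his theorem to conclude in the case of intersections of quadrics.

In section 6 we allow the equations to degenerate, and we obtain

\medskip
{\bf Theorem 6.1}:
{\it In every dimension $n \geq 3$, a deformation in the large of a smooth cubic hypersurface is a smooth cubic hypersurface, and a deformation in the large of a smooth complete intersection of two quadrics is a smooth complete intersection of two quadrics.}
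\medskip

For $n=3$ this is due to Nakamura (\cite{nak96}, cubics) and to Dorsch (\cite{do14}, two quadrics). If all the fibres are assumed to be projective, it follows from Fujita's classification (\cite{fu80}). The theorem answers Question 1.3 of \cite{do14} for these two classes. Together with the theorems of Siu and Hwang, which we reprove on the way, it covers all the complete intersections of index $\geq n-1$. For index $n-2$ the analogous statement is false, by an example of Mori (Remark 6.2).

\section{The central fibre}

Unless otherwise stated, $\pi : \Xi \ra \Delta$ is a family such that, for $t \neq 0$, $X_t$ is a smooth complete intersection of dimension $n \geq 3$ and of type $(d_1, \dots, d_c)$. Here $d_k \geq 2$, and $c=0$ is allowed. We shrink $\Delta$ around $0$ whenever convenient.

\begin{lem}\label{pic}
1) All the fibres are Moishezon, and $\Pic(\Xi) \cong \Pic(X_t) \cong \Z$ for all $t$. This also holds for any family in which one fibre is a Fano complete intersection of dimension $\geq 3$. We denote by $L$ the generator extending $\hol(1)$.

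2) There are an analytic set $\Sigma \subset X_0$ of codimension $\geq 2$ and an integer $r>0$ such that sections of $L^r$ embed $X_0 \setminus \Sigma$. If $W \subset X_0$ is an irreducible analytic set of positive dimension, not contained in $\Sigma$, then $H^0(W, L^{-m})=0$ for all $m>0$.

3) The divisor of a non zero section of $L$ on $X_0$ is reduced and irreducible. Two linearly independent sections have no common divisor.
\end{lem}

\begin{proof}
If $K_{X_t}$ or its dual is ample for $t$ in a non empty open set, then it is big on every fibre, by semicontinuity in the analytic Zariski topology. If $K_{X_t}$ is trivial we use \cite[Theorem 1.1]{pop}: if $X_t$ is Moishezon for all $t \neq 0$, so is $X_0$.

Moishezon manifolds have a Hodge decomposition. By Lefschetz' theorem $b_1=0$ and $H^2(X_t,\Z) \cong \Z$, so $h^{0,1}=h^{0,2}=0$ on every fibre. Then $H^1(\hol_{\Xi})=H^2(\hol_{\Xi})=0$, and the exponential sequence gives 1).

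By semicontinuity $L$ is big on $X_0$. Thus every non zero effective divisor belongs to $|L^m|$ for some $m \geq 1$, which gives 3).

Let $X' \ra X_0$ be a modification with $X'$ projective. It is an isomorphism outside a set $\Sigma \subset X_0$ of codimension $\geq 2$. A very ample bundle on $X'$ coincides over $X_0 \setminus \Sigma$ with some $L^r$, and its sections extend to $X_0$ by Hartogs' theorem. Finally, let $\tau \neq 0$ be a section of $L^{-m}$ on $W$. Then $\tau^r s^m$ is constant on $W$ for each section $s$ of $L^r$, so $W$ is mapped to a point, a contradiction.
\end{proof}

Let $P \ra \Xi$ be the complement of the zero section in $L^{-1}$. Local sections of $L^m$ are the functions on $P$ which are homogeneous of {\bf weight} $m$. Let $\A$ be the sheaf of $\C^*$-invariant vector fields on $P$ which annihilate $t$. It is locally free of rank $n+1$ on $\Xi$, and contains the {\bf Euler field} $\eps$. We put $\A(m) := \A \otimes L^m$.

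If $h$ is a local generator of $L$, a section of $\A(-m)$ has the form
$$ D = h^{-m} (\vartheta + p\, \eps), \qquad \vartheta(h)=0, $$
where $p$ is a function and $\vartheta$, the {\bf symbol} of $D$, is a vector field along the fibres of $\pi$. We evaluate homogeneous objects at points of $\Xi$ by setting $h=1$. We say that $D$ is tangent to an analytic set if $\vartheta$ is.

\begin{lem}\label{wahl}
Let $W$ be as in Lemma \ref{pic}, let $m \geq 1$, and let $D \neq 0$ be a section of $\A(-m)|_W$ tangent to $W$. Then $\vartheta \neq 0$ and $m=1$.

Moreover, every point $q \in W \setminus \Sigma$ with $\vartheta(q) \neq 0$ lies on a rational curve $C \subset W$ with $L \cdot C = 1$, which contains a point $y$ where $D$ is a non zero multiple of $\eps$.
\end{lem}

\begin{proof}
If $\vartheta=0$, then $D$ yields a non zero section of $L^{-m}|_W$, which is impossible.

$D$ acts on $\bigoplus_i H^0(W,L^i)$ as a derivation of degree $-m$, and this ring is zero in negative degrees. So each section of $L^r$ is killed by a power of $D$, and restricts to a polynomial on an integral curve of $D$ in $P$. By Lemma \ref{pic}, the integral curve of $\vartheta$ through $q$ is therefore an arc of a rational curve $C \subset W$, and $d := L \cdot C >0$.

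Let $\iota : \PP^1 \ra C$ be the normalization. Derivations lift to the normalization (\cite{sei66}), so the symbol lifts to a non zero section $\tilde\vartheta$ of $T_{\PP^1} \otimes \iota^* L^{-m}$, a line bundle of degree $2-md$. The local forms $p/\tilde\vartheta$ define a meromorphic connection on $\iota^* L$. Since $d \neq 0$, this connection has a pole $s_0$, which is necessarily a zero of $\tilde\vartheta$.

Hence $2-md \geq 1$, that is, $m=d=1$. The zero $s_0$ is then simple, so $p(s_0) \neq 0$, and we take $y := \iota(s_0)$.
\end{proof}

\begin{cor}\label{van}
Let $H \subset X_0$ be the divisor of a non zero section $\sigma$ of $L$. Then $H^0(H, \A(-m)|_H)=0$ for $m \geq 2$.
\end{cor}

\begin{proof}
If $D$ is such a section, then $D(\sigma) \in H^0(H, L^{1-m})=0$. Thus $D$ is tangent to the reduced irreducible divisor $H$, and Lemma \ref{wahl} applies.
\end{proof}

\section{Presentations and their vector fields}

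Let $E := \C^{n+c+1}$ and $x \in E \otimes H^0(\Xi, L)$. Let $F_1, \dots, F_c$ be homogeneous polynomials on $E$, of degrees $d_1, \dots, d_c$, whose coefficients are meromorphic in $t$, with poles only at $t=0$. Assume that, for $t \neq 0$, $x$ embeds $X_t$ as the smooth complete intersection $\{F_1 = \dots = F_c = 0\}$. For $u \in \A$ and $w,w' \in E$ we put
$$ Ju := u(x), \qquad G_k(w) := dF_k(x)(w), \qquad B_k(w,w') := d^2F_k(x)(w,w'). $$
We get a complex, which over $t \neq 0$ is an exact sequence of vector bundles:
$$ 0 \ra \A \stackrel{J}{\longrightarrow} E \otimes L \stackrel{G}{\longrightarrow} \bigoplus_k L^{d_k} \ra 0 .$$

\begin{df}
The pair $(x,F)$ is a {\bf presentation} with {\bf exponents} $e_k$, where $0 \leq e_k \leq d_k-1$, if
\begin{itemize}
\item $x$ is not identically zero on $X_0$, and $G$ is holomorphic on $\Xi$;
\item on $X_0$ we have $G_k = \sigma^{e_k} G'_k$, where $0 \neq \sigma \in H^0(X_0,L)$, and $G'$ is holomorphic and has rank $c$ outside a subset of codimension $\geq 2$ of $X_0$.
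\end{itemize}
The presentation is {\bf integral} if the coefficients of the $F_k$ are holomorphic. We denote by $\Pi \subset E$ the span of the values of $x$ on $X_0$.
\end{df}

Fix a presentation. By a {\bf multiple of $G$} we mean a linear expression $w \mapsto \sum_k s_k G_k(w)$, where the $s_k$ are holomorphic and independent of $w$. Since $G$ has rank $c$ at the general point of $X_0$, the $s_k$ are unique, and the expression is divisible by $t^i$ only if all the $s_k$ are.

\begin{lem}\label{exact}
A local holomorphic homomorphism $\lambda$ from $E \otimes L$ to a vector bundle such that $\lambda J=0$ is a multiple of $G$.
\end{lem}

\begin{proof}
Where $G$ has rank $c$, its kernel is a subbundle, equal to $\im J$ for $t \neq 0$. There $\lambda$ factors through $G$. The remaining points form a set of codimension $\geq 2$ in $\Xi$, and the coefficients extend by Hartogs' theorem.
\end{proof}

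The ideal of maximal minors of $J$ contains a power of $t$ near the compact set $X_0$. So there is a least integer $a \geq 0$, the {\bf order} of the presentation, such that near each point of $X_0$ there is a holomorphic $v : E \otimes L \ra \A$ with $vJ=t^a$.

Apply Lemma \ref{exact} to $t^a - Jv$. We get holomorphic $E$-valued functions $\nu_k$, of weight $1-d_k$, such that
\begin{equation}\label{basic}
vJ = t^a, \qquad Jv + \sum_k \nu_k G_k = t^a, \qquad G_k(\nu_l) = t^a \delta_{kl}.
\end{equation}
The last equality follows by applying $G_k$ to the second. By the same lemma, the other local choices are exactly
\begin{equation}\label{gauge}
v' = v + \sum_k u_k G_k, \qquad \nu'_k = \nu_k - J u_k, \qquad u_k \in \A(-d_k).
\end{equation}

For $w \in E$ we define the local vector field $D_w := v(w) \in \A(-1)$. Then
\begin{align}
D_w x &= t^a w - \sum_l \nu_l G_l(w), \label{dx} \\
D_w G_k(w') &= t^a B_k(w,w') - \sum_l B_k(w',\nu_l) G_l(w). \label{dg}
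\end{align}

Our aim is to reach the case $a=0$, because of the following criterion.

\begin{lem}\label{crit}
Assume that the coefficients of $F$ are holomorphic, that $F(x)=0$, and that $J$ is injective and $G$ has rank $c$ at every point of a fibre $X_t$. Then $x$ embeds $X_t$ as the smooth complete intersection $\{F=0\}$. This applies to $X_0$ for an integral presentation of order $0$.
\end{lem}

\begin{proof}
Since $x = J\eps$ has no zeros, it defines an immersion of $X_t$ into $Y := \{F=0\}$, and $Y$ is smooth of dimension $n$ along the image. The image is thus open and closed in $Y$, which is connected. So $Y$ is a smooth complete intersection, hence simply connected, and the covering $X_t \ra Y$ is an isomorphism. The last assertion follows from (\ref{basic}).
\end{proof}

The next lemma is a purity statement on the thickenings of $X_0$.

\begin{lem}\label{div}
Let $b \geq 1$, and let $m$ satisfy $m+d_k-e_k \geq 2$ for all $k$. Let $\varphi_{\alpha} : E \otimes L \ra \A(-m)$ be holomorphic homomorphisms, defined on open sets covering $X_0$. Assume that, modulo $t^b$,

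i) each $\varphi_{\alpha}$ is a multiple of $G$ near the general points of $X_0$;

ii) each difference $\varphi_{\alpha} - \varphi_{\beta}$ is locally a multiple of $G$.

Then, modulo $t^b$, each $\varphi_{\alpha}$ is everywhere locally a multiple of $G$.
\end{lem}

\begin{proof}
Let first $b=1$, and work on $X_0$. By i) and Hartogs' theorem, $\varphi_{\alpha} = \sum_k s'_{\alpha k} G'_k$ with $s'_{\alpha k}$ holomorphic. The quotients $s_{\alpha k} := s'_{\alpha k}/\sigma^{e_k}$ are meromorphic sections of $\A(-m-d_k)$, and by ii) their differences are holomorphic.

Suppose that for some $k$ their maximal pole order along $H = \{\sigma=0\}$ is $e \geq 1$. Then the $\sigma^e s_{\alpha k}$ glue to a non zero section of $\A(e-m-d_k)|_H$. As $e \leq e_k$, this contradicts Corollary \ref{van}.

For $b>1$, the case just treated allows us to subtract multiples of $G$, on a finer covering, so that $\varphi_{\alpha} = t \psi_{\alpha}$. The $\psi_{\alpha}$ satisfy i) and ii) modulo $t^{b-1}$, and we conclude by induction.
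\end{proof}

\begin{cor}\label{nonzero}
If $a>0$ and $e_k \leq d_k-2$ for all $k$, then at a general point of $X_0$ the map $v$ is not zero on $\ker G$.
\end{cor}

\begin{proof}
Otherwise Lemma \ref{div}, with $m=0$ and $b=1$, gives locally $v = \sum_k s_k G_k + t v'$. Then $v'J = t^{a-1}$, against the minimality of $a$.
\end{proof}

We now show that the fields $D_w$ commute along the zeros of $G$.

\begin{prop}\label{second}
Assume that $a>0$ and that the $t^a B_k$ are holomorphic. Then the functions $B_k(w,\nu_l)$ are holomorphic, hence so are
$$ \xi_l(w) := D_w \nu_l + \sum_k \nu_k B_k(w,\nu_l). $$
Locally there are holomorphic vector fields $\gamma_l(w)$, linear in $w$, such that:

1) $\xi_l - J \gamma_l$ is a multiple of $G$. In particular $\xi_l(w)(y) \in \im J(y)$ wherever $G(y)=0$.

2) $[D_w,D_{w'}]$ vanishes wherever $G$ does. If $c=1$, then
$$ [D_w,D_{w'}] = G(w) \gamma(w') - G(w') \gamma(w). $$
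\end{prop}

\begin{proof}
The functions $B_k(w',\nu_l)$ have poles at most along $X_0$. By (\ref{dg}) the sum $\sum_l B_k(w',\nu_l) G_l$ is holomorphic, so they have none.

From (\ref{dx}) and (\ref{dg}) we get
$$ J[D_w,D_{w'}] = \sum_l \big( \xi_l(w') G_l(w) - \xi_l(w) G_l(w') \big). $$
Setting $\varphi_l := v \xi_l$, this gives
\begin{equation}\label{br}
t^a [D_w,D_{w'}] = \sum_l \big( \varphi_l(w') G_l(w) - \varphi_l(w) G_l(w') \big).
\end{equation}
Applying $D_w$ to $G_k(\nu_l) = t^a \delta_{kl}$ we also get
\begin{equation}\label{gxi}
G_k(\xi_l(w)) = \sum_i B_k(\nu_l,\nu_i) G_i(w).
\end{equation}

We check the hypotheses of Lemma \ref{div} for $\varphi_l$, with $m=d_l$ and $b=a$. The right hand side of (\ref{br}) extends to an $\hol$-bilinear form divisible by $t^a$. Where $G$ has rank $c$, evaluate it on local sections $w,w'$ with $G(w)=0$ and $G_k(w') = \delta_{kl}$. We find $\varphi_l(w) \equiv 0$ modulo $t^a$, which gives i).

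For ii), make the change (\ref{gauge}). We compute modulo multiples of $G$ and modulo images under $J$ of holomorphic fields:
\begin{align*}
D'_w \nu'_l &\equiv D_w \nu_l - u_l(D_w x) \equiv D_w \nu_l + \sum_k \nu_k B_k(w,Ju_l), \\
\sum_k \nu'_k B_k(w,\nu'_l) &\equiv \sum_k \nu_k B_k(w,\nu_l) - \sum_k \nu_k B_k(w,Ju_l).
\end{align*}
So $\xi'_l \equiv \xi_l$. Using $vJ=t^a$ and (\ref{gxi}), we see that $v'\xi'_l - v\xi_l$ is a multiple of $G$ modulo $t^a$.

Therefore $\varphi_l = \sum_i s_{li} G_i + t^a \gamma_l$, with $s_{li}$ and $\gamma_l$ holomorphic. By (\ref{basic}),
$$ t^a \xi_l = J\varphi_l + \sum_k \nu_k G_k(\xi_l). $$
By (\ref{gxi}), then, $t^a(\xi_l - J\gamma_l)$ is a multiple of $G$, and 1) follows. Finally, (\ref{br}) becomes
$$ [D_w,D_{w'}] = \sum_l \big( G_l(w)\gamma_l(w') - G_l(w')\gamma_l(w) \big) + \sum_{l,i} \frac{s_{li}-s_{il}}{t^a}\, G_l(w) G_i(w'). $$
The last sum is holomorphic and $G$ has generically rank $c$ on $X_0$, so its coefficients are holomorphic. This proves 2).
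\end{proof}

\section{Vertices}

In this section we assume:
\begin{center}
$(*)$ \quad $a>0$, and the entries of the $t^a B_k$ belong to the ideal $(t,x)$.
\end{center}
This holds for every integral presentation of positive order.

Let $S \subset X_0$ be the set where both $x$ and $G$ vanish. By (\ref{dx}) and (\ref{dg}) the fields $D_w$ are tangent to $S$. By (\ref{gauge}) the restriction of $v$ to $S$ does not depend on any choice.

\begin{df}
A point $y \in S$ is a {\bf vertex} if $D_w(y) = \eps$ for some $w \in E$. A vertex is {\bf centred} if there is a formal section of $\pi$ through $y$ along which $x = t^a w(t)$, with $w(t) \in E[[t]]$.
\end{df}

\begin{lem}\label{exist}
Let $q \in X_0 \setminus \Sigma$ and $w \in E$ satisfy $z := x(q) \neq 0$, $G(w)(q)=0$ and $D_w(q) \neq 0$. Let $\mathcal I \subset \hol_{X_0}$ be generated by the $G_k(w)$ and by the $\lambda(x)$, for all linear forms $\lambda$ vanishing at $z$. If $D_w$ preserves $\mathcal I$, then there is a vertex $y$ with $z \in \im J(y)$.

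For an integral presentation, $D_w$ always preserves $\mathcal I$.
\end{lem}

\begin{proof}
Let $W$ be an irreducible component through $q$ of the zero set of $\mathcal I$. By (\ref{gauge}), the local fields $D_w$ glue on $W$, and they are tangent to $W$. Along $W$ we have $D_w x=0$. Since $\eps(x)(q) = z \neq 0$, the symbol of $D_w$ is not zero at $q$; in particular $\dim W>0$.

Take $C$ and $y$ from Lemma \ref{wahl}, so that $D_w(y) = p\eps$ with $p \neq 0$. Then (\ref{dx}) gives $x(y)=0$, and (\ref{dg}) together with $(*)$ gives $G(y)=0$. So $y$ is a vertex. On the normalization of $C$ we have $x = s z$, where $s \neq 0$ is a section of $\hol_{\PP^1}(1)$. Its zero lies over $y$ and is simple. Differentiating there, we get $z \in \im J(y)$.

In the integral case $G_k(w)$ is, on $X_0$, a homogeneous polynomial in $x$ vanishing at $z$. So $\mathcal I$ is generated by the $\lambda(x)$, and is preserved by (\ref{dx}).
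\end{proof}

Let $\hat\hol$ be the completed local ring of $\Xi$ at $y$, and $\mm$ its maximal ideal.

\begin{lem}\label{jordan}
Let $\vartheta$ be a derivation of $\hat\hol$ with $\vartheta(t)=0$ and $\vartheta(\mm) \subset \mm$. Let $\bb \subset \mm$ be an invariant ideal containing $t^a$. If $\vartheta$ is invertible on $\bb/(\mm\bb+(t^a))$, then there is a formal section along which $\bb$ restricts to $(t^a)$.
\end{lem}

\begin{proof}
The semisimple parts of $\vartheta$ on the algebras $\hat\hol/\mm^N$ define a derivation $\vartheta_s$ of $\hat\hol$, which kills $t$ and preserves $\bb$. Choose coordinates $t, \zeta_1, \dots, \zeta_n$ which are eigenvectors of $\vartheta_s$.

By Nakayama's lemma, $\bb$ is generated by $t^a$ and by eigenvectors of $\vartheta_s$ with non zero eigenvalue. The expansion of such an eigenvector contains no pure power of $t$. So it vanishes on the section $\zeta_1 = \dots = \zeta_n=0$.
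\end{proof}

\begin{prop}\label{centre}
Every vertex of an integral presentation is centred.
\end{prop}

\begin{proof}
Let $D_w(y)=\eps$. Using (\ref{gauge}) we arrange that all the $\nu_l(y)$ lie in a fixed complement $E'$ of $\im J(y)$ in $E$. Define $\Theta : E \ra E'$ by
$$ \Theta(w') := \sum_k \nu_k(y)\, B_k(w,w')(y). $$
Since $\nu_l$ has weight $1-d_l$, we have $\xi_l(w)(y) = (1-d_l)\nu_l(y) + \Theta\nu_l(y)$. This vector lies in $E'$, and also in $\im J(y)$ by Proposition \ref{second}. Hence it is zero. The image of $\Theta$ is contained in the span of the $\nu_l(y)$, so the eigenvalues of $\Theta$ are among $0$ and the $d_l-1$.

Let $\bb := (t^a,x)$, and let $\vartheta$ be the symbol of $D_w$. By (\ref{dx}), $\vartheta$ preserves $\bb$, and
$$ -\vartheta x \equiv (1+\Theta) x \quad \bmod \ \mm\bb+(t^a). $$
As $1+\Theta$ is invertible, Lemma \ref{jordan} applies.
\end{proof}

\begin{prop}\label{const}
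Near a centred vertex $y$, the subspace $\ker v \subset E$ is constant on $S$.
\end{prop}

\begin{proof}
We have $v(x) = vJ\eps = t^a\eps$. Hence the field $D := D_{w(t)}$ equals $\eps$ along the formal section. Let $u$ be a local section of $\A$. Along the section, Euler's formula gives
$$ t^a G_k(w(t)) = d_k F_k(x) = 0, \qquad t^a B_k(w(t),Ju) = (d_k-1) G_k(Ju) = 0. $$
So $u(Dx)=0$ there, by (\ref{dx}), while $D(ux)=ux$. Thus $J[D,u]=Ju$ along the section, and by applying $v$ we get $[D,u]=u$.

Now restrict to $X_0$, and let $\vartheta$ be the symbol of $D$. The equality $[D,u](y)=u(y)$, for all $u$, has two consequences:
\begin{itemize}
\item $\vartheta f \equiv -f$ modulo $\mm^2$, for each function $f$ vanishing at $y$;
\item $[D,U](y)=0$ for each section $U = h^{-1}u$ of $\A(-1)$.
\end{itemize}

Since $D$ is tangent to $S$, the operator $\nabla U := h[D,U]$ acts on $M := \A(-1) \otimes \hol_{S,y}$, where $S$ is taken with its reduced structure. It satisfies $\nabla(fU) = \vartheta(f)U + f\nabla U$. Therefore it acts on $\mm^i M/\mm^{i+1}M$ as multiplication by $-i$, and by Krull's theorem it is injective on $\mm M$.

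If $w' \in \ker v(y)$, then $D_{w'} \in \mm M$, and $\nabla D_{w'}=0$ by Proposition \ref{second}. So $D_{w'}$ vanishes on $S$ near $y$. Thus $\ker v(y)$ is contained in the kernel at the nearby points of $S$, and equality holds by semicontinuity of the rank.
\end{proof}

\begin{cor}\label{span}
Assume that all the vertices are centred, and that for general $q \in X_0$ there is a vertex $y$ with $x(q) \in \im J(y)$. Then there is a subspace $K \neq E$ such that
$$ \Pi \subset \sum_y \im J(y) \subset K, $$
the sum being taken over the vertices $y$ with $\ker v(y) = K$.
\end{cor}

\begin{proof}
By Proposition \ref{const}, $\ker v$ takes only countably many values on the set of vertices, and these are proper subspaces of $E$. By Baire's theorem, for one such value $K$ the corresponding points $q$ lie in no proper analytic subset of $X_0$. Their images $x(q)$ then span $\Pi$. The second inclusion holds because $vJ=0$ on $X_0$.
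\end{proof}

\section{Nondeformability of complete intersections}

\begin{lem}\label{quad}
Assume that an integral presentation of order $a>0$ has a vertex $y$. Then all the $d_k$ are equal to $2$. Moreover there is $w_0 \in E$ such that, at $y$ and for every choice of the $\nu_l$,
$$ B_k(w_0,\nu_l) = \delta_{kl}, \qquad B_k(w_0, \im J) = 0. $$
\end{lem}

\begin{proof}
By Proposition \ref{centre} there is a formal section with $x = t^a w(t)$. Along it $G_k$ is divisible by $t^{a(d_k-1)}$. Since $G_k(\nu_k)=t^a$, we get $d_k=2$. Then $G_k = t^a B_k(w(t),\cdot)$ along the section. The two formulae, with $w_0 := w(0)$, follow from (\ref{basic}) and from $GJ=0$.
\end{proof}

\begin{prop}\label{main}
Assume that the family has an integral presentation with $e_k \leq d_k-2$ for all $k$. Then it has an integral presentation of order $0$, and $X_0$ is a smooth complete intersection of type $(d_1, \dots, d_c)$. If some $d_k \geq 3$, the given presentation already has order $0$.
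\end{prop}

\begin{proof}
Suppose that $a>0$. By Corollary \ref{nonzero}, Lemma \ref{exist} and Proposition \ref{centre}, the hypotheses of Corollary \ref{span} are satisfied. By Lemma \ref{quad}, $d_k=2$, hence $e_k=0$, for all $k$. This proves the last assertion.

\medskip
{\bf Claim.} {\it For $t=0$ the quadrics $F_k$ vanish on $\Pi$.}

Let $K$ be as in Corollary \ref{span}, let $y$ be a vertex with $\ker v(y)=K$, and let $w \in K$. As $D_w(y)=0$, Proposition \ref{second} says that, at $y$,
$$ \sum_k \nu_k B_k(w,\nu_l) \in \im J. $$
Pairing with $w_0$, we get $B_k(w,\nu_l(y))=0$ for all $k,l$. This holds for every choice of $\nu_l$, and by (\ref{gauge}) we can add to $\nu_l(y)$ any vector of $\im J(y)$. Hence $B_k(K,\im J(y))=0$, and Corollary \ref{span} gives $B_k(\Pi,\Pi)=0$.
\medskip

Write $E = \Pi \oplus \Pi'$, where $\Pi' \neq 0$. Accordingly $x = (x_1, t x_2)$, with $x_2$ holomorphic. Define
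$$ \tilde x := (x_1,x_2), \qquad \tilde F_k(z_1,z_2) := t^{-1} F_k(z_1, t z_2). $$
By the Claim, $\tilde F_k$ has holomorphic coefficients, and the columns of $G$ in the directions of $\Pi$ vanish on $X_0$. The columns of $G$ in the directions of $\Pi'$ are also columns of the new Jacobian matrix. So $(\tilde x, \tilde F)$ is again an integral presentation with exponents $0$.

The submodule of the stalk $(\pi_*L)_0$ generated by the components of $x$ has strictly increased. The stalk is Noetherian, so after finitely many steps we reach order $0$, and Lemma \ref{crit} applies.
\end{proof}

If all the $d_k$ are equal to $d$, there is a natural choice of $(x,F)$, which we call {\bf saturated}. The sheaves $\pi_* L^m$ are torsion free, hence free. We take for $x$ a basis of $\pi_* L$, and for $F$ a basis of the kernel of $\mathrm{Sym}^d \pi_* L \ra \pi_* L^d$.

The components of $x$ stay linearly independent on $X_0$, since a combination vanishing there is divisible by $t$ (cf. the proof of \cite[Lemma 2.4]{cat04}, for $1$-forms). Likewise the $F_k$ stay independent for $t=0$. In view of Lemma \ref{pic}, we have:

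\begin{itemize}
\item[(S1)] $\Pi=E$, and the inverse image under $x$ of a linear subspace of codimension $\geq 2$ has codimension $\geq 2$ in $X_0$;
\item[(S2)] a non zero quadratic form vanishing on $x(X_0)$ is irreducible, that is, it has rank $\geq 3$.
\end{itemize}

\begin{oss}\label{siu}
For projective spaces and for quadrics, (S1) and (S2) show that the saturated choice is an integral presentation with exponents $0$. So Proposition \ref{main} contains the theorems of Siu and Hwang.
\end{oss}

\begin{teo}
Let $F_1, \dots, F_c$ be homogeneous polynomials with coefficients holomorphic on $\Delta$, defining for each $t \in \Delta$ a smooth complete intersection $Y_t \subset \PP^{n+c}$ of dimension $n \geq 3$. Let $\pi : \Xi \ra \Delta$ be a family such that $X_t \cong Y_t$ for $t \neq 0$. Then $X_0 \cong Y_0$.
\end{teo}

\begin{proof}
We may assume that no $F_k$ is linear. By Remark \ref{siu} we may also assume that $Y_t$ is neither a projective space nor a quadric.

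\medskip
{\bf Step I.} {\it After a base change, there is $x \in E \otimes H^0(\Xi,L)$, not identically zero on $X_0$, which maps $X_t$ isomorphically onto $Y_t$ for $t \neq 0$.}

Let $x^0$ be a basis of $\pi_*L$. Let $I \subset \Delta \times \PP(\mathrm{End}\, E)$ be the analytic set of pairs $(t,A)$ such that each $F_k(Ax^0)$ is zero in the fibre of $\pi_* L^{d_k}$ at $t$.

An isomorphism $X_t \cong Y_t$ preserves $\hol(1)$, so it is linear. Thus $I^0 := I \setminus \{ t \det A = 0 \}$ maps onto the punctured disk. Its closure is analytic and proper over $\Delta$, so it has a point over $0$. Choose a holomorphic disk through this point which is otherwise contained in $I^0$, and pull back both families to it. This does not change the central fibres. We take for $x$ the section $Ax^0$, divided by a suitable power of the new parameter.

Since $Y_0$ is smooth, $G$ has rank $c$ wherever $x \neq 0$.

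\medskip
{\bf Step II.} {\it On $X_0$, the components of $x$ are not all proportional.}

Otherwise $x = \sigma z$ on $X_0$, with $z$ constant, and $G_k = \sigma^{d_k-1} dF_k(z)$. So $(x,F)$ is an integral presentation with $e_k = d_k-1$. Its order is positive, because $v(x) = t^a \eps$ and $x$ vanishes on $H = \{\sigma=0\}$.

We show that there is a vertex. If $v$ is not zero on $\ker G$ at a general point of $X_0$, this follows from Lemma \ref{exist}. Otherwise choose vectors $w_k$ with $dF_l(z)(w_k) = \delta_{kl}$. On $X_0$ we then have
$$ v = \sum_k s_k G_k, \qquad s_k := D_{w_k}/\sigma^{d_k-1}. $$
By (\ref{gauge}), the polar parts of the $s_k$ are globally defined. They are not all zero, by the minimality of $a$, as in Corollary \ref{nonzero}.

If $s_k$ has a pole of order $e \geq 1$ along $H$, then $\sigma^e s_k$ gives a non zero section of $\A(e-d_k)|_H$. By Corollary \ref{van}, $e = d_k-1$. So $D_{w_k}|_H$ is a non zero global section of $\A(-1)|_H$. It is tangent to $H$, since (\ref{dx}) reads $D_{w_k}(\sigma) z = -\sigma^{d_k-1}\nu_k$. As $H \subset S$, Lemma \ref{wahl} provides a vertex.

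By Lemma \ref{quad}, all the $d_k$ are $2$, and the $\nu_l$ are linearly independent at the vertex. But on $X_0$ the map $\sum_l \nu_l G_l = -Jv$ takes values in $\C z$, hence so does each $\nu_l$. Therefore $c \leq 1$, which is a case we have excluded.

\medskip
{\bf Step III.} By Step II and Lemma \ref{pic}, the zero set of $x$ has codimension $\geq 2$ in $X_0$. So $(x,F)$ is an integral presentation with exponents $0$. If some $d_k \geq 3$, Proposition \ref{main} and Lemma \ref{crit} show that $x$ maps $X_0$ isomorphically onto $Y_0$.

Otherwise we have $c \geq 2$ quadrics. Proposition \ref{main} embeds $\Xi$ as a family of smooth complete intersections, projectively equivalent to $\{Y_t\}$ over $\C((t))$. We apply \cite[Th\'eor\`eme 2.1, Lemme 2.2]{ben13}: except for quadric hypersurfaces, a projective equivalence between the generic fibres of two families of smooth complete intersections over $\C[[t]]$ extends over $\C[[t]]$. Hence $X_0 \cong Y_0$.
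\end{proof}

Taking $\{Y_t\}$ constant we obtain

\begin{cor}
Every smooth complete intersection of dimension $\geq 3$ is globally nondeformable.
\end{cor}

\section{Deformations in the large of cubics and of intersections of two quadrics}

\begin{teo}
Let $X$ be a smooth complete intersection of dimension $n \geq 3$ and of type $(3)$ or $(2,2)$. Then every deformation in the large of $X$ is a smooth complete intersection of the same type.
\end{teo}

\begin{proof}
{\bf Step I. Reduction to limits.}

Consider any family in which one fibre $X_{t_1}$ is such a complete intersection. Lemma \ref{pic} provides $L$. As $H^1(X_{t_1},L^m)=0$, the sheaves $\pi_*L^m$ commute with base change near $t_1$, and are generated there by products of sections of $L$.

Since $\Delta$ is Stein, the coordinates and the equations of $X_{t_1}$ extend over $\Delta$ to $x$ and $F$ with $F(x)=0$. The points where $J$ or $G$ drops rank form an analytic set disjoint from $X_{t_1}$, so its image in $\Delta$ is discrete. By Lemma \ref{crit}, all the other fibres are smooth complete intersections of the given type.

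We are thus reduced to the situation of section 2, and we take the saturated choice of $(x,F)$.

\medskip
{\bf Step II. Two quadrics.}

On $X_0$, $G$ drops rank exactly where $x$ lies in the kernel $K_{\lambda}$ of some member of the pencil spanned by $F_1,F_2$. By (S2), all the members have rank $\geq 3$.

Outside a finite set of values of $\lambda$ the $K_{\lambda}$ form a vector bundle, possibly zero. For $\lambda \neq \lambda'$, the spaces $K_{\lambda}$ and $K_{\lambda'}$ are orthogonal for two members, hence for the whole pencil. By continuity the fibres of this bundle span a totally isotropic subspace, and such a subspace has codimension $\geq 2$.

So all the kernels lie in finitely many subspaces of codimension $\geq 2$. By (S1) we have an integral presentation with exponents $0$, and Proposition \ref{main} applies.

\medskip
{\bf Step III. Cubics.}

Let $t^j$ be the highest power of $t$ dividing $dF(x)$. We use the equation $t^{-j}F$, so that $G = t^{-j}dF(x)$.

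On $X_0$, the common divisor of the components of $G$ lies in $|L^e|$, with $0 \leq e \leq 2$. If $e=2$, then $G$ is proportional to a constant linear form, and $G(x)=0$ contradicts (S1). So we have a presentation with exponent $e \leq 1$. If $j=0$ it is integral, and Proposition \ref{main} ends the proof.

It remains to exclude the case $j>0$, where $x(X_0)$ lies in the singular locus of the limit cubic. Let $T := d^3F$, so that $B = t^{-j}T(x,\cdot,\cdot)$. On $X_0$ we have $T(x,x,\cdot)=0$.

Let $q \in X_0$ be general, and $z := x(q)$. The quadratic form $T_z := T(z,\cdot,\cdot)|_{t=0}$ is non zero by (S1), and vanishes on $x(X_0)$. By (S2), it has rank $\geq 3$.

If $w$ is a local section of $\ker G$ near $q$, formula (\ref{dg}) shows that $t^{a-j}T(x,w,\cdot)$ is holomorphic. If $j>a$, the kernel of $T_z$ would then contain a hyperplane. Hence $a \geq j>0$. We put $T' := t^{a-j}T$. Then $t^aB = T'(x,\cdot,\cdot)$, and assumption $(*)$ holds.

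We shall verify the two hypotheses of Corollary \ref{span}. Its conclusion $\Pi \neq E$ contradicts (S1), and this will prove the theorem.

\medskip
{\bf Claim 1.} {\it There is a vertex $y$ with $z \in \im J(y)$.}

We choose $w \in \ker G(q)$ such that $D_w(q) \neq 0$ and, for $t=0$, $T'(z,w,w)=0$. If $j<a$, then $T'$ vanishes for $t=0$, and we use Corollary \ref{nonzero}.

If $j=a$, the image of the hyperplane $\ker G(q)$ in $E/\ker T_z$ has dimension $\geq 2$. So it contains a non zero isotropic vector, which we lift to $w \in \ker G(q)$. By (\ref{dg}), $D_wG(w')(q) = T_z(w,w')$ for all $w'$, so $D_w(q) \neq 0$.

In both cases, on $X_0$,
$$ D_w x = -\nu\, G(w), \qquad D_w G(w) = T'(x,w,w) - B(w,\nu) G(w). $$
Here $T'(\cdot,w,w)$ is a linear form vanishing at $z$. Thus $D_w$ preserves the ideal $\mathcal I$ of Lemma \ref{exist}, and the claim follows.

\medskip
{\bf Claim 2.} {\it Every vertex $y$ is centred.}

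Let $D_w(y)=\eps$, and let $\vartheta$ be the symbol of $D_w$. The ideal $\bb := (x,G)$ contains $t^a = G(\nu)$, and is preserved by $\vartheta$. Define two functions and two numbers:
$$ g := G(w), \quad \rho := T'(x,w,w), \quad \mu := B(w,\nu)(y), \quad \beta := T'(\nu,w,w)(y). $$
Modulo $\mm\bb+(t^a)$, formulae (\ref{dx}) and (\ref{dg}) read
$$ -\vartheta x \equiv x + \nu g, \qquad -\vartheta G(w') \equiv 2G(w') - T'(x,w,w') + B(w',\nu) g. $$
In particular
$$ -\vartheta g \equiv (2+\mu) g - \rho, \qquad -\vartheta\rho \equiv \beta g + \rho. $$
Modulo the span of $g$ and $\rho$, the only possible eigenvalues of $-\vartheta$ are $1$ and $2$. By Lemma \ref{jordan}, it suffices to make a choice of $v$ for which the determinant $2+\mu+\beta$ is not zero.

The change (\ref{gauge}) subtracts $u(g+\rho)(y)$ from $\mu+\beta$. So we are done unless
\begin{equation}\label{flat}
u(g+\rho)(y)=0 \quad \text{for all } u \in \A,
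\end{equation}
which we now assume.

By Proposition \ref{second}, 1), at $y$ we have $(\mu-2)\nu = J\gamma(w)$. Applying the linear form $T'(\cdot,w,w)$, we get
\begin{equation}\label{one}
(\mu-2)\beta = \gamma(w)(\rho)(y).
\end{equation}
On the other hand, (\ref{dx}) and (\ref{dg}) give
$$ [D_{w_1},D_{w_2}]\, g = G(w_1)\eta(w_2) - G(w_2)\eta(w_1), $$
where
$$ \eta(w') := D_{w'}\big(B(w,\nu)\big) + B(w,\nu)B(w',\nu) - T'(\nu,w,w'). $$

Compare this with Proposition \ref{second}, 2). The linear form $w' \mapsto \eta(w') - \gamma(w')(g)$ has zero wedge product with $G$, so it kills $\im J$. By Lemma \ref{exact} it is a multiple of $G$, and it vanishes at $y$. Take $w'=w$; since $B(w,\nu)$ has weight $-1$, we obtain
\begin{equation}\label{two}
-\mu + \mu^2 - \beta = \gamma(w)(g)(y).
\end{equation}

Adding (\ref{one}) and (\ref{two}), and using (\ref{flat}), we find
$$ \mu^2 - \mu + (\mu-3)\beta = 0, \quad \text{that is,} \quad (3-\mu)(2+\mu+\beta) = 6. $$
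Hence $2+\mu+\beta \neq 0$. This proves Claim 2 and the theorem.
\end{proof}

\begin{oss}
Theorem 5.4 fails for $n=2$, because the quadric surface specializes to the Hirzebruch surface $\mathbb{F}_2$.

Theorem 6.1 fails for quartics (Mori, \cite{mo75}). For general forms $f_2,f_4$ of degrees $2$ and $4$, the equations $y^2 = f_4(x)$, $ty = f_2(x)$ in $\PP(1,\dots,1,2)$ define smooth quartics which specialize to a double cover of a quadric. Theorem 5.4 shows that such a limit can occur only when the hypersurfaces have no smooth limit as hypersurfaces. Mori's question for prime degrees $\geq 5$ (cf. \cite{o-s20}) is not decided by our results.
\end{oss}

\end{document}
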